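# A logarithmic stable range for the cohomology of braid groups and related groups with coefficients in symmetric powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider braid groups, mapping class groups, automorphism groups of free groups, $GL_n(\mathbb Z)$ and $Sp_{2n}(\mathbb Z)$, acting on the $k$-th symmetric power of their natural representation. The known stable ranges for the integral cohomology are linear in $k$. We prove that, localized at $p$, the $i$-th cohomology group is stable once $n$ exceeds a constant multiple of $i+1+\log_pk$. For braid groups $p$ must be odd. For a general Schur module the logarithm is replaced by the total number of base $p$ digits of the parts of the partition. Dickson invariants show that this dependence is optimal up to a constant.

## 1. Introduction

This article concerns the integral cohomology of the braid group $B_n$, and of four other classical families of groups, with coefficients in symmetric powers of a geometric representation.

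For $B_3$ and $SL_2(\mathbb Z)$ these groups were computed by Callegaro, Cohen and Salvetti [CCS1]; see [CCS2] for congruence subgroups. The free part comes from modular forms. The $p$-torsion of $H^1$ is a divided power algebra on the two Dickson invariants, the first of which has degree $p+1$. Those authors ask about $B_n$ for all $n$, a question raised over the reals in [CP]. The first symmetric power was treated in [CS].

The general tool for large $n$ is twisted homological stability, due to Dwyer [Dw], van der Kallen [vdK], Ivanov [Iv], and Randal-Williams and Wahl [RWW]. For the $k$-th symmetric power it requires $n$ to grow linearly with $k$. Miller, Patzt, Petersen and Randal-Williams [MPPRW] discovered that rationally much more is true. For irreducible coefficients, the range depends on the number of rows of the partition and not on its size. Together with [BDPW], this has applications to moments of $L$-functions. Their proof rests on Borel's work on the real cohomology of arithmetic groups, and they point out that the corresponding integral assertions are false.

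We determine the correct integral statement for Schur modules, up to a constant. At the prime $p$, a row of length $k$ costs the number of digits of $k$ in base $p$. For symmetric powers this improves the known range exponentially. For example, it gives
$$H^i\big(GL_n(\mathbb Z);\operatorname{Sym}^k\mathbb Z^n\big)=0\qquad\text{for }1\le k<2^{\,n-C(i+1)},$$
where $C$ is an absolute constant. The logarithm cannot be removed. The obstruction is the higher rank analogue of the class of degree $p+1$ in [CCS1].

The main new ingredient is a resolution of divided powers by permutation modules on tuples of vectors, in which the length of the tuples is logarithmic in $k$. It is constructed from the translation action of a finite vector space on its polynomial functions. No automorphic input is used.

Section 2 introduces the groups and the results we quote, and Section 3 contains the statements. The resolution is constructed in Section 4 and applied to finite classical groups in Section 5. Section 6 passes from the finite groups to the infinite ones. Section 7 proves optimality and lists what remains open.

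## 2. General results and main tools

Fix a prime $p$ and put $\mathbb F=\mathbb F_p$. We consider the following groups $G_n$ and lattices $V_n$.

- **Linear families.** $G_n=GL_n(\mathbb Z)$ or $\operatorname{Aut}(F_n)$, and $V_n$ is $\mathbb Z^n$ or its dual.
- **Symplectic families.** $G_n=Sp_{2n}(\mathbb Z)$ or the mapping class group of a genus $n$ surface with one boundary component, and $V_n=\mathbb Z^{2n}$.
- **Braid family.** $G_n=B_n$ acts on $\widetilde V_n=\mathbb Z^n$ by
$$\sigma_a:\ e_a\mapsto 2e_a-e_{a+1},\qquad e_{a+1}\mapsto e_a,$$
fixing the other basis vectors. It preserves the functional $\partial(e_a)=1$ and the alternating form $\omega(e_a,e_b)=1$ $(a<b)$. We put $V_n=\ker\partial$.

In the braid family, $V_n$ is the first homology of the double cover of a disc branched at $n$ points. For $n=3$ it is the representation of [CCS1]. *For this family $p$ is assumed odd, except in Proposition 3.4.*

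Let $E_n$ be the reduction mod $p$ of $V_n$, or of $\widetilde V_n$ in the braid family. Let $Q_n$ be the image of $G_n$ in $GL(E_n)$. In the three cases it is
$$\{g\in GL_n(\mathbb F):\det g=\pm1\},\qquad Sp_{2n}(\mathbb F),\qquad \operatorname{Aut}(E_n,\omega,\partial).$$
For the last identification see [AC, BPS].

Each family is a braided monoidal groupoid with $G_0=1$. The products $G_a\times G_b\to G_{a+b}$ are injective, and $E_{a+b}=E_a\oplus E_b$ equivariantly. The same holds for the $Q_n$.

Let $X_\bullet(G_n)$ be the augmented chain complex of the space of destabilizations of [RWW], indexed by the number of vertices. Thus
$$X_q(G_n)=\mathbb F[G_n/G_{n-q}],\qquad 0\le q\le n.$$
The differential is the alternating sum of the maps $gG_{n-q}\mapsto g(1\times\beta_{q,j})G_{n-q+1}$, for $1\le j\le q$. Here the $\beta_{q,j}\in G_q$ are braidings independent of $n$. Define $X_\bullet(Q_n)$ in the same way.

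**Proposition 2.1.** *There is a constant $b$, independent of $p$, such that $X_\bullet(G_n)$ and $X_\bullet(Q_n)$ have no homology in degree $q$ when $n>b(q+1)$.*

This summarizes known connectivity theorems. For the $G_n$, and for general linear and symplectic groups over fields, they are collected in [RWW, §5]. The condition $\det=\pm1$ does not change $X_q$ for $q<n$. For $\operatorname{Aut}(E_n,\omega,\partial)$ the theorem is due to Sierra and Wahl [SW].

Let $\Gamma^k(V)=\operatorname{Sym}^k(V^*)^*$ be the $k$-th divided power. For $\mathbf k=(k_1,\dots,k_l)$ put $\Gamma^{\mathbf k}=\Gamma^{k_1}\otimes\dots\otimes\Gamma^{k_l}$. For a covariant functor $\Phi$ write
$$R_d(G_n;\Phi)=H_d\big(G_n,G_{n-1};\Phi(E_n),\Phi(E_{n-1})\big),$$
and similarly for $Q_n$. These groups measure the failure of stability.

The coefficient system $\Gamma^{\mathbf k}(E_n)$ has finite degree. The usual stability theorem [RWW, Theorem A; SW] therefore gives the following.

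**Proposition 2.2.** *For fixed $d$ and $\mathbf k$, we have $R_d(Q_n;\Gamma^{\mathbf k})=0$ for all sufficiently large $n$.*

## 3. Main results

Let $d_p(k)$ be the number of base $p$ digits of $k$, with $d_p(0)=0$. For a partition or multi-index put
$$\|\lambda\|_p=\sum_j d_p(\lambda_j).$$
Let $S_\lambda$ be the Schur functor over $\mathbb Z$, normalized so that $S_{(k)}=\operatorname{Sym}^k$. Let $W_\lambda(V)=S_\lambda(V^*)^*$ be the Weyl functor.

**Theorem 3.1.** *There is an absolute constant $C$ with the following property. For each family of Section 2, each prime $p$ (odd for braid groups) and each partition $\lambda$, the restriction map*
$$H^i\big(G_n;S_\lambda(V_n^*)\big)\longrightarrow H^i\big(G_{n-1};S_\lambda(V_{n-1}^*)\big)\tag{1}$$
*is an isomorphism after localization at $p$ whenever*
$$n\ \ge\ C\big(i+1+\|\lambda\|_p\big).$$
*The same holds for the stabilization map in homology with coefficients $W_\lambda(V_n)$.*

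Since $\|\lambda\|_p$ does not increase with $p$, the range for $p=2$ is valid over $\mathbb Z$. For braid groups, the range for $p=3$ is valid over $\mathbb Z[1/2]$.

When $p>\lambda_1$, the number $\|\lambda\|_p$ is the number of rows of $\lambda$. So rationally we obtain a range of the same shape as that of [MPPRW], with worse constants but without Borel's theorem.

For symmetric powers we can be more precise. Put $\varepsilon=2$ for braid groups and $\varepsilon=1$ otherwise.

**Theorem 3.2.** *For $\lambda=(k)$, the conclusion of Theorem 3.1 holds whenever*
$$n\ \ge\ \varepsilon\, d_p(k)+C(i+1).$$

**Corollary 3.3.** *Let $G_n$ be $GL_n(\mathbb Z)$ or $\operatorname{Aut}(F_n)$, acting on $V_n=H_1(F_n;\mathbb Z)$, and let $\lambda\ne\emptyset$. Then*
$$H^i\big(G_n;S_\lambda(V_n^*)\big)=0\qquad\text{for }n\ge C(i+1+\|\lambda\|_2).$$
*Moreover $H^i(G_n;\operatorname{Sym}^kV_n^*)=0$ for $1\le k<2^{\,n-C(i+1)}$.*

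These three statements are proved in Section 6. The next one, proved in Section 7, shows that the number of digits is the right quantity.

**Proposition 3.4.** *Let $n\ge2$, let $r$ be the rank of $V_n$, and let $(r_1,\dots,r_l)$ be any partition of $r$. Put $\eta=2$ for the linear families with $p$ odd, and $\eta=1$ otherwise. Put*
$$\lambda_j=\eta\,\frac{p^{r_j}-1}{p-1}.$$
*Then $\|\lambda\|_p=r$, and (1) fails to be a $p$-local isomorphism in degree $0$ or in degree $1$. For braid groups and $p=2$, it fails in one of these degrees already for $\lambda=(n)$.*

For the linear families, Theorem 3.2 is therefore sharp up to the additive term $C(i+1)$.

The algebraic result behind these statements is the following.

**Theorem 3.5.** *On finite dimensional $\mathbb F_p$-vector spaces there is an exact sequence of functors*
$$\cdots\to P_1\to P_0\to\Gamma^{\mathbf k}\to0,$$
*in which $P_i$ is a finite sum of copies of $V\mapsto\mathbb F[V^{m}]$, with $m=3i+\|\mathbf k\|_p$.*

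That polynomial functors have some resolution by finite sums of the functors $\mathbb F[V^m]$ is a lemma of Schwartz [Sc]; see [Ku] for this category of functors. The new point is the bound on $m$.

## 4. Resolutions of symmetric powers

We prove the dual of Theorem 3.5. Let $\mathcal F$ be the category of contravariant functors from finite dimensional $\mathbb F$-vector spaces to $\mathbb F$-vector spaces. It contains
$$S^k(V)=\operatorname{Sym}^k(V^*),\qquad S^{\le k}=\bigoplus_{a\le k}S^a,\qquad I_m(V)=\operatorname{Map}(V^m,\mathbb F).$$
We have $I_a\otimes I_b=I_{a+b}$. For a vector space $U$, Yoneda's lemma gives
$$\operatorname{Hom}(A,I_m\otimes U)=\operatorname{Hom}(A(\mathbb F^m),U).$$
In particular $I_m\otimes U$ is injective.

Let $\mathcal N_t$ be the class of functors $A$ with $A(\mathbb F^t)=0$. Such a functor also vanishes in smaller dimensions. For every $N$, the kernel of the canonical map $N\to I_t\otimes N(\mathbb F^t)$ belongs to $\mathcal N_t$.

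Let $Y$ be a functor, or a cochain complex of functors in non-negative degrees. Define
$$t_i(Y)=\min\{t\ge0:\ \operatorname{Ext}^j(A,Y)=0\text{ for all }A\in\mathcal N_t,\ j\le i\}.$$

**Lemma 4.1.** *Let $Y$ be a functor and let $m_0\le m_1\le\cdots$.*

1. *If $t_j(Y)\le m_j$ for all $j\le i$, there is an exact sequence $0\to Y\to J^0\to\dots\to J^i$ with $J^j=I_{m_j}\otimes U_j$. This also holds for $i=\infty$. If $Y$ has finite dimensional values, the $U_j$ can be taken finite dimensional.*
2. *Conversely, such a sequence implies $t_i(Y)\le m_i$.*
3. *We have $t_i(I_s\otimes Y)\le s+t_i(Y)$.*

*Proof.* Suppose that $0\to Y\to J^0\to\dots\to J^{j-1}\to N^j\to0$ is exact, and let $A\in\mathcal N_{m_j}$. Then $\operatorname{Ext}^j(A,Y)=\operatorname{Hom}(A,N^j)$.

If this group vanishes for all such $A$, the map $N^j\to I_{m_j}\otimes N^j(\mathbb F^{m_j})$ is injective. This proves (1). If $N^j$ embeds in $J^j$, the group vanishes, which proves (2). For (3), tensor a sequence as in (1) with $I_s$. ∎

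We begin with a bound which is linear in $k$.

**Lemma 4.2.** $t_i(S^k)\le i+k$.

*Proof.* Write $Y(V\oplus\mathbb F)=Y(V)\oplus\Delta Y(V)$. Write also $\mathbb F[V^*]=\mathbb F\oplus\bar P(V)$, where $\bar P$ is spanned by the elements $[\varphi]-[0]$. The functor $-\otimes\bar P$ is left adjoint to $\Delta$, and both are exact. Hence
$$\operatorname{Ext}^j(A\otimes\bar P,Y)=\operatorname{Ext}^j(A,\Delta Y).$$

Let $A\in\mathcal N_t$ with $t\ge1$. The counit $\Delta A\otimes\bar P\to A$ sends $x\otimes([\varphi]-[0])$ to $(1,\varphi)^*x$. We claim it is onto.

Write $V=V'\oplus\mathbb F$, with projections $\pi$ and $\varphi$. An element $y\in\Delta A(V')\subset A(V)$ is the image of $(\pi\oplus1)^*y\otimes([\varphi]-[0])$. The summand $\pi^*A(V')$ is in the image by induction on the dimension, starting from $A(0)=0$. This proves the claim.

Both $\Delta A$ and the kernel $A'$ of the counit belong to $\mathcal N_{t-1}$. The exact sequence
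$$\operatorname{Ext}^{j-1}(A',Y)\to\operatorname{Ext}^j(A,Y)\to\operatorname{Ext}^j(\Delta A,\Delta Y)$$
gives $t_i(Y)\le1+\max\{t_{i-1}(Y),\,t_i(\Delta Y)\}$, where the first term is omitted for $i=0$. Since $S^0=I_0$ and $\Delta S^k=S^{\le k-1}$, induction on $i+k$ finishes the proof. ∎

To do better we use translations. Call $M$ an *affine functor* if it is contravariant for all affine maps. The main example is $S^{\le k}$.

For such an $M$, the group $V$ acts on $M(V)$ through the translations $\tau_v$. The standard cochain complexes of these actions form a complex $C^\bullet M$ in $\mathcal F$, with $C^sM=I_s\otimes M$. The construction is exact in $M$.

**Lemma 4.3.** *For an affine functor $M$, we have $t_i(M)\le1+t_i(C^\bullet M)$.*

*Proof.* For $J\in\mathcal F$ define an affine functor $\widehat J(V)=\operatorname{Map}(V,J(V))$. An affine map $f$ with linear part $f_0$ acts by $(f^*h)(v)=f_0^*h(f(v))$. As an object of $\mathcal F$, the functor $\widehat J$ is $I_1\otimes J$. As a $V$-module, $\widehat J(V)$ is coinduced, so $C^\bullet\widehat J\simeq J$.

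If $N$ is affine, a morphism $\pi:N\to J$ in $\mathcal F$ induces a morphism of affine functors
$$\widehat\pi:N\to\widehat J,\qquad \widehat\pi(x)(v)=\pi(\tau_v^*x).$$

Put $t=t_i(C^\bullet M)$ and $N^0=M$. For $j\le i$ we construct exact sequences of affine functors
$$0\to N^j\to\widehat{J^j}\to N^{j+1}\to0,\qquad J^j=I_t\otimes U_j.$$
Suppose that $N^j$ has been constructed, and let $Z=H^0(C^\bullet N^j)$ be its subfunctor of translation invariants. For $A\in\mathcal N_t$, all the groups $\operatorname{Ext}^*(A,C^\bullet\widehat{J^s})$ with $s<j$ vanish. Dimension shifting gives
$$\operatorname{Hom}(A,Z)=\operatorname{Ext}^0(A,C^\bullet N^j)=\operatorname{Ext}^j(A,C^\bullet M)=0.$$
Thus $Z$ embeds in $J^j=I_t\otimes Z(\mathbb F^t)$.

Since $J^j$ is injective, this embedding extends to a morphism $\pi:N^j\to J^j$. The map $\widehat\pi$ is injective on translation invariants. Since $V$ is a $p$-group, every nonzero $\mathbb F[V]$-module has nonzero invariants. Hence $\widehat\pi$ is injective, and we let $N^{j+1}$ be its cokernel.

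As $\widehat{J^j}=I_{t+1}\otimes U_j$, Lemma 4.1(2) applies. ∎

Put $Y_k=C^\bullet S^{\le k}$.

**Lemma 4.4.** *We have $H^0(Y_k)\cong S^{\le\lfloor k/p\rfloor}$. For $s>0$, the map $H^s(Y_k)\to H^s(Y_{k+p-1})$ is zero.*

*Proof.* First let $V=\mathbb F$. The cohomology of $V$ with coefficients in $\mathbb F[x]$ is computed by the periodic complex
$$D:\quad \mathbb F[x]\xrightarrow{\ \delta\ }\mathbb F[x]\xrightarrow{\ \delta^{p-1}\ }\mathbb F[x]\xrightarrow{\ \delta\ }\cdots,\qquad \delta=\tau_1^*-1.$$
The polynomials
$$e_{a,c}=\binom xa(x^p-x)^c,\qquad 0\le a<p,\quad c\ge0,$$
form a basis adapted to the degree filtration. They satisfy $\delta e_{a,c}=e_{a-1,c}$ for $a>0$, and $\delta e_{0,c}=0$.

Define a homotopy $h$ as follows. On the target of $\delta$, send $e_{a,c}$ to $e_{a+1,c}$ for $a<p-1$. On the target of $\delta^{p-1}$, send $e_{0,c}$ to $e_{p-1,c}$. Send all other basis elements to zero. Then $h$ is a homotopy from the identity to a projection $\pi$ of $D$ onto $H^0(D)=\mathbb F[x^p-x]$. The map $h$ raises polynomial degree by at most $p-1$, and $\pi$ does not raise it.

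For $V=\mathbb F^r$, the cohomology $H^*(V;S^{\le k}(V))$ is computed by the part of $D^{\otimes r}$ of polynomial degree at most $k$. The homotopy
$$\sum_j\pi^{\otimes(j-1)}\otimes h\otimes1^{\otimes(r-j)}$$
contracts $D^{\otimes r}$ onto its $H^0$ and raises degree by at most $p-1$. This proves the second assertion.

The invariants are the polynomials in the $x_j^p-x_j$. The map $x\mapsto x^p-x$ is linear and natural in $x\in V^*$. The induced map on polynomials multiplies degrees by $p$, which gives the first assertion. ∎

Write $T_i(k)=t_i(S^{\le k})$.

**Proposition 4.5.** *With $k'=k+i(p-1)$, we have*
$$T_i(k)\ \le\ 1+\max\Big\{T_i(\lfloor k'/p\rfloor),\ \max_{0\le s<i}\big(s+T_{i-1-s}(k')\big)\Big\}.$$

*Proof.* Let $t$ be the maximum on the right, let $A\in\mathcal N_t$, and let $j\le i$. By Lemma 4.3 it suffices to prove that $\operatorname{Ext}^j(A,Y_k)=0$.

The truncations of $Y_k$ filter this group. The graded pieces are subquotients of $\operatorname{Ext}^{j-s}(A,H^s(Y_k))$, for $0\le s\le j$. By Lemma 4.4, passing from $Y_k$ to $Y_{k+p-1}$ lowers each positive filtration index.

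After $i$ such steps, the image of $\operatorname{Ext}^j(A,Y_k)$ in $\operatorname{Ext}^j(A,Y_{k'})$ comes from
$$\operatorname{Ext}^j\big(A,S^{\le\lfloor k'/p\rfloor}\big)=0.$$
Therefore $\operatorname{Ext}^j(A,Y_k)$ is a quotient of $\operatorname{Ext}^{j-1}(A,Y_{k'}/Y_k)$.

The term of degree $s$ of $Y_{k'}/Y_k$ is a direct summand of $I_s\otimes S^{\le k'}$. By Lemma 4.1(3) and the choice of $t$, its $\operatorname{Ext}^{j-1-s}$ vanishes. Hence $\operatorname{Ext}^{j-1}(A,Y_{k'}/Y_k)=0$. ∎

*Proof of Theorem 3.5.* We claim that
$$T_i(k)\le3i+e\qquad\text{whenever}\qquad k<i+\max(i,1)\,p^e.\tag{2}$$
We use induction on $i$, and then on $e$. For $e=0$ we have $k\le2i$, and Lemma 4.2 applies.

Let $e\ge1$ and write $k=i+\kappa$, so that $k'=\kappa+ip$. Then
$$\lfloor k'/p\rfloor=i+\lfloor\kappa/p\rfloor<i+\max(i,1)\,p^{e-1}.$$
Thus $1+T_i(\lfloor k'/p\rfloor)\le3i+e$.

Now let $0\le s<i$ and put $i'=i-1-s$. We have $i\le(s+2)\max(i',1)$ and $2(s+2)\le p^{s+2}$. Consequently
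$$k'<i(p^e+p)\le2ip^e\le\max(i',1)\,p^{e+s+2}.$$
The induction hypothesis gives
$$1+s+T_{i'}(k')\le1+s+3i'+e+s+2=3i+e-s.$$
Proposition 4.5 now proves (2).

Taking $e=d_p(k)$, we obtain $t_i(S^k)\le3i+d_p(k)$. By Lemma 4.1, $S^k$ has a resolution whose $i$-th term is a finite sum of copies of $I_{3i+d_p(k)}$. Tensor these resolutions for $k_1,\dots,k_l$ and dualize. ∎

## 5. Homology of the finite groups

In this section and the next, $c$ denotes an absolute constant which may increase from one statement to the next. We write $\|\mathbf k\|$ for $\|\mathbf k\|_p$.

**Lemma 5.1.** *For the linear and symplectic families,*
$$R_d(Q_n;\mathbb F[V^m])=0\qquad\text{if }n>m+c(d+1).$$

*Proof.* Let $n\ge m+1$. Every $Q_n$-orbit in $E_n^m$ meets $E_{m+1}^m$ in a single $Q_{m+1}$-orbit. This follows from linear algebra in the linear case and from Witt's theorem in the symplectic case. By Shapiro's lemma, it suffices to prove stability with constant coefficients for the stabilizers $Q_n(x)$ of a tuple $x\in E_{m+1}^m$.

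Let $L$ be the span of $x$. Define a semi-simplicial set $\Sigma_n$ as follows.

- In the symplectic case, its simplices are sequences of mutually orthogonal hyperbolic pairs in $L^\perp$.
- In the linear case, they are sequences of pairs $(v_a,\varphi_a)\in E_n\times E_n^*$ with $\varphi_a(v_b)=\delta_{ab}$ and $\varphi_a(L)=0$.

For $q\le n-m-1$, the group $Q_n(x)$ is transitive on sequences of length $q$, with stabilizer $Q_{n-q}(x)$. The faces of the standard sequence are related by permutations of the last $q$ summands, and these permutations centralize $Q_{n-q}(x)$.

Consider the analogous semi-simplicial set for $L^\perp/(L\cap L^\perp)$, respectively $E_n/L$. This space has genus, respectively dimension, at least $n-m$. The set $\Sigma_n$ is obtained from it by giving each vertex an arbitrary label from $(L\cap L^\perp)^2$, respectively from $L$.

The unordered, unlabelled complexes are weakly Cohen–Macaulay of dimension at least a fixed increasing linear function of $n-m$ [RWW, Theorem 2.10, §§5.3–5.4]. Adding labels gives a complete join, which preserves this property [HW, Proposition 3.5]. Ordering the vertices then preserves the connectivity bound [RWW, Proposition 2.14].

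Thus the connectivity of $\Sigma_n$ grows linearly in $n-m$, uniformly in $p$ and $x$. Quillen's stability argument [RWW, Theorem 3.1] gives the result. ∎

**Proposition 5.2.** *For every family,*
$$R_d(Q_n;\Gamma^{\mathbf k})=0\qquad\text{if }n>\varepsilon\|\mathbf k\|+c(d+1).$$

*Proof.* For the linear and symplectic families, use the resolution of Theorem 3.5. We need $R_{d-i}(Q_n;P_i)=0$ for $0\le i\le d$. By Lemma 5.1 this holds if
$$n>\|\mathbf k\|+3i+c(d-i+1).$$
Taking $c\ge3$ proves the assertion. Tensoring the resolution with $\mathbb F[V]$ proves it also for $\mathbb F[V]\otimes\Gamma^{\mathbf k}$, with $\|\mathbf k\|$ increased by one.

We reduce the braid family to the symplectic one. The radical of $\omega$ on $E_{2g+1}$ is spanned by $u=e_1-e_2+\dots+e_{2g+1}$, and $\partial u=1$. With $U_g=\ker\partial$, we have
$$E_{2g+1}=U_g\oplus\mathbb Fu,\qquad Q_{2g+1}=Sp(U_g).$$

*From $2g-1$ to $2g+1$.* The exact sequence $0\to U_g\to E_{2g+1}\to\mathbb F\to0$ is compatible with stabilization. It filters $\Gamma^{\mathbf k}(E_{2g+1})$ with quotients $\Gamma^{\mathbf k'}(U_g)$, where $\mathbf k'\le\mathbf k$ componentwise. Since $\|\mathbf k'\|\le\|\mathbf k\|$, the symplectic case applies to each quotient. So this double stabilization is an isomorphism on $H_d$ for $g>\|\mathbf k\|+c(d+2)$.

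*From $2g$ to $2g+1$.* Projection along $u$ identifies $E_{2g}$ isometrically with $U_g$. It identifies $\partial$ with $\omega(v,-)$ for some $v\ne0$. Then $Q_{2g}$ is the stabilizer of $v$, and $E_{2g}\to E_{2g+1}$ is the map $x\mapsto(x,\omega(v,x))$.

By Shapiro's lemma, the stabilization map is therefore
$$\theta_g:\ H_d\big(Sp(U_g);\mathbb F[U_g\smallsetminus0]\otimes\Gamma^{\mathbf k}(U_g)\big)\longrightarrow H_d\big(Sp(U_g);\Gamma^{\mathbf k}(U_g\oplus\mathbb F)\big),$$
induced by $[w]\otimes\gamma\mapsto(1,\omega(w,-))_*\gamma$.

This formula is natural for isometric embeddings $U_g\to U_{g+1}$. The coefficients on the left are a natural summand of $\mathbb F[U_g]\otimes\Gamma^{\mathbf k}(U_g)$. Those on the right are a sum of modules $\Gamma^{\mathbf k'}(U_g)$ with $\mathbf k'\le\mathbf k$. By the symplectic case, both the source and the target of $\theta_g$ are stable for $g\ge\|\mathbf k\|+1+c(d+2)$.

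By Proposition 2.2, $\theta_g$ is an isomorphism for all sufficiently large $g$. Hence it is an isomorphism throughout the range just stated.

It follows that the step from $2g-1$ to $2g$ is an isomorphism in this range too. Enlarging $c$ completes the proof. ∎

## 6. Homology of the groups $G_n$

The strategy of transferring stability from a quotient, using the destabilization complexes of both families, is due to [MPPRW]. Our coefficients are multiplicative, which allows a short direct argument. The module $K$ below is a version of the Koszul complex of [EVW].

Fix $l$ and put
$$M_n=\bigoplus_{\mathbf k\in\mathbb N^l}\Gamma^{\mathbf k}(E_n).$$
The decomposition $E_{a+b}=E_a\oplus E_b$ gives equivariant isomorphisms $M_a\otimes M_b\cong M_{a+b}$. Using normalized bar complexes and the shuffle product, we obtain a map of differential graded algebras
$$\mathcal A=\bigoplus_nC_*(G_n;M_n)\longrightarrow\mathcal B=\bigoplus_nC_*(Q_n;M_n).$$
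They are graded by the *weight* $n$ and the *multidegree* $\mathbf k$, as well as homologically. Their parts of weight zero are $\mathbb F$.

All tensor products over $\mathcal A$ will be derived, and all modules will have non-negative gradings. For a right module $Y$ write
$$\operatorname{Tor}_d(Y)=H_d(Y\otimes_{\mathcal A}\mathbb F).$$
Filtering a left module $Z$ by weight gives trivial modules as quotients, and the filtration is finite in each weight. Consequently:

$(*)$ *The group $H_*(Y\otimes_{\mathcal A}Z)$ has a filtration whose associated graded is a subquotient of $\operatorname{Tor}_*(Y)\otimes H_*(Z)$, compatibly with all gradings.*

**Lemma 6.1.** *The group $\operatorname{Tor}_d(\mathcal B)$ vanishes in weights $n>b(d+1)$.*

*Proof.* Define
$$K=\bigoplus_nC_*\big(G_n;X_\bullet(G_n)\otimes M_n\big),$$
and define $K'$ in the same way using the $Q_n$. The maps
$$gG_{n-q}\longmapsto(1\times g)G_{a+n-q}$$
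are $(G_a\times G_n)$-equivariant and commute with the differentials of $X_\bullet$. They make $K$ a left $\mathcal A$-module. Likewise $K'$ is a left $\mathcal B$-module, and there is a compatible map $K\to K'$.

Filter both modules by $q$. By Shapiro's lemma, the $q$-th quotients are quasi-isomorphic to the free modules $\mathcal A\otimes M_q$ and $\mathcal B\otimes M_q$, shifted by $q$. Therefore
$$\mathcal B\otimes_{\mathcal A}K\simeq K'.$$
By Proposition 2.1, $H_d(K)$ and $H_d(K')$ vanish in weights $n>b(d+1)$.

Let $K^+\subset K$ be the part of positive weight, so that $K/K^+=\mathbb F$. There is an exact sequence
$$H_d(K')\to\operatorname{Tor}_d(\mathcal B)\to H_{d-1}(\mathcal B\otimes_{\mathcal A}K^+).$$
We use induction on $d$. By $(*)$, a nonzero class on the right requires nonzero classes in $\operatorname{Tor}_{d'}(\mathcal B)$ and $H_{d''}(K^+)$, with $d'+d''=d-1$. Its weight is at most
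$$b(d'+1)+b(d''+1)=b(d+1).$$
The same bound holds for the group on the left. ∎

**Proposition 6.2.** *For every family,*
$$R_d(G_n;\Gamma^{\mathbf k})=0\qquad\text{if }n>\varepsilon\|\mathbf k\|+c(d+1).$$

*Proof.* Take $c\ge3b$, and at least as large as in Proposition 5.2.

Let $Y$ be the cone of $\mathcal A\to\mathcal B$, viewed as a right $\mathcal A$-module. Since $G_n\to Q_n$ is onto, $\mathcal A\to\mathcal B$ is an isomorphism on $H_0$ and is onto on $H_1$. Thus $H_{d'}(Y)$, and hence $\operatorname{Tor}_{d'}(Y)$, vanishes for $d'\le1$. For $d'\ge2$, Lemma 6.1 shows that $\operatorname{Tor}_{d'}(Y)$ is concentrated in weights
$$n'\le b(d'+1)\le c(d'-1).\tag{3}$$

Let $\sigma\in\mathcal A$ be the $0$-cycle $1\in M_1$, of weight one and multidegree zero. Right multiplication by $\sigma$ is the stabilization map. Its cone $Z$ is a left $\mathcal A$-module. In weight $n\ge1$ and multidegree $\mathbf k$ we have
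$$H_d(Z)=R_d(G_n;\Gamma^{\mathbf k}),\qquad H_d(\mathcal B\otimes_{\mathcal A}Z)=R_d(Q_n;\Gamma^{\mathbf k}).$$
Consider the exact sequence
$$H_{d+1}(Y\otimes_{\mathcal A}Z)\to H_d(Z)\to H_d(\mathcal B\otimes_{\mathcal A}Z).$$
The group on the right vanishes in the stated range by Proposition 5.2.

Suppose the group on the left is nonzero in weight $n$ and multidegree $\mathbf k$. By $(*)$, there is a nonzero class in some $\operatorname{Tor}_{d'}(Y)$, of weight $n'$. There is also a nonzero class in $H_{d+1-d'}(Z)$, of weight $n-n'$ and multidegree $\mathbf k''\le\mathbf k$. Since $d'\ge2$, induction on $d$ applies to the second class. Together with (3), it gives
$$n\le c(d'-1)+\varepsilon\|\mathbf k''\|+c(d+2-d')\le\varepsilon\|\mathbf k\|+c(d+1).$$
So the group on the left also vanishes in the stated range. ∎

*Proof of Theorems 3.1 and 3.2.* We first work mod $p$, in homology.

In the braid family we must replace $E_n$ by $V_n/p$. Multiplication by $\partial$ on polynomials dualizes to exact sequences
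$$0\to\Gamma^k(V_n/p)\to\Gamma^k(E_n)\to\Gamma^{k-1}(E_n)\to0,$$
compatible with stabilization. If $\mathbf k$ has $l$ nonzero entries, tensoring these sequences gives a right resolution of $\Gamma^{\mathbf k}(V_n/p)$ of length $l$. Its terms are sums of modules $\Gamma^{\mathbf k'}(E_n)$ with $\mathbf k'\le\mathbf k$.

Thus, for every family, the relative homology with coefficients $\Gamma^{\mathbf k}(V_n/p)$ vanishes in degree $d$ when
$$n>\varepsilon\|\mathbf k\|+c(d+l+1).\tag{4}$$
The case $l\le1$ is the range needed for Theorem 3.2.

For Weyl functors we use the highest weight structure of the Schur algebra [Do]. The projective cover of $W_\mu$ is a summand of $\Gamma^\mu$. It is filtered by one copy of $W_\mu$ and by functors $W_\nu$ with $\nu$ strictly dominating $\mu$. Hence $W_\lambda$ has a left resolution by sums of summands of functors $\Gamma^\mu$, with $\mu$ dominating $\lambda$.

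Such a $\mu$ has at most $l(\lambda)$ parts, where $l(\lambda)$ is the number of parts of $\lambda$. We have $\log_p(1+x)\le d_p(x)\le1+\log_p(1+x)$. Concavity of the logarithm therefore gives
$$\|\mu\|\le l(\lambda)+\sum_j\log_p(1+\mu_j)\le l(\lambda)+\sum_j\log_p(1+\lambda_j)\le2\|\lambda\|.$$
Since also $l(\lambda)\le\|\lambda\|$, the bound (4) gives the range of Theorem 3.1 for the relative homology with coefficients $W_\lambda(V_n/p)$.

Finally, all the integral homology groups involved are finitely generated. Vanishing of the relative groups mod $p$ in degrees at most $i+1$ therefore implies their vanishing after localization at $p$. The Universal Coefficient Theorem gives the same for relative cohomology with the dual coefficients. The long exact sequences give both theorems. ∎

*Proof of Corollary 3.3.* The stable homology with coefficients in a polynomial functor of $V_n$ which vanishes at $0$ is zero. This is due to Betley [Be] for $GL_n(\mathbb Z)$, and to Djament and Vespa [DV] for $\operatorname{Aut}(F_n)$. Apply the homological form of Theorems 3.1 and 3.2 at every prime, and then the Universal Coefficient Theorem. ∎

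## 7. Dickson invariants, comparisons and questions

*Proof of Proposition 3.4.* In base $p$, the number $\lambda_j$ consists of $r_j$ digits equal to $\eta$. So $\|\lambda\|_p=r$.

Let $v_1,\dots,v_l$ be variable vectors in $V_n\otimes\overline{\mathbb F}$. Write $v^{[s]}$ for the vector obtained by raising the coordinates of $v$ to the power $p^s$. Consider the polynomial
$$D=\det\big(v_1^{[0]},\dots,v_1^{[r_1-1]},\ \dots,\ v_l^{[0]},\dots,v_l^{[r_l-1]}\big).$$
It is nonzero: placing the $v_j$ in complementary coordinate subspaces turns it into a product of Moore determinants [Di]. An element of $GL_r(\mathbb F)$ multiplies $D$ by its determinant. So $D^\eta$ is $G_n$-invariant, of multidegree $\lambda$.

The polynomial $D$ is unchanged when a multiple of $v_a$ is added to $v_j$ with $a<j$, because $r_a\ge r_j$. The polynomials of multidegree $\lambda$ with this property form the Schur module $S_\lambda((V_n/p)^*)$ [DEP]. Moreover, $D$ vanishes when all the $v_j$ lie in $V_{n-1}\otimes\overline{\mathbb F}$.

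Restriction on $H^0$ with coefficients mod $p$ is therefore not injective. By the Universal Coefficient Theorem, (1) cannot be a $p$-local isomorphism in both degrees $0$ and $1$.

For $p=2$, the braid group permutes the coordinates $x_1,\dots,x_n$ of $\widetilde V_n/2$. The same argument applies to the restriction of $x_1\cdots x_n$ to $V_n/2$. ∎

For $B_3$ and $l=1$, the polynomial $D$ is, up to sign,
$$xy(x^{p-1}-y^{p-1}).$$
This is the class $\mathcal P_p$ of [CCS1]. For general $n$, the same construction gives an unstable class in polynomial degree $(p^{n-1}-1)/(p-1)$. Theorem 3.2 shows that, for odd $p$, the group $H^i(B_n;\operatorname{Sym}^kV_n^*)$ is $p$-locally stable for all $k<p^{\lfloor(n-C(i+1))/2\rfloor}$.

These results do not compute $H^*(B_n;\operatorname{Sym}^kV_n^*)$ in all degrees. In the range obtained, they reduce that problem to the stable groups, whose rational part is computed in [BDPW]. We have not optimized $C$, and the following questions remain.

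1. For the symplectic and braid families, Theorem 3.2 and Proposition 3.4 differ by a factor of two in the coefficient of $\log_pk$. Which is the true threshold?
2. Does Theorem 3.1 hold for the Weyl modules of the symplectic group, as well as for the Schur modules considered here?
3. Beyond the threshold, is the unstable $p$-torsion in low cohomological degrees again described by divided power algebras on Dickson invariants, as it is for $B_3$?
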